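\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newtheorem{TheoIntro}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Def*}{Definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Exa}[Theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcZ}{\mathcal{Z}}
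\newcommand{\Hsp}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{Representation theory of quantized real semisimple Lie groups: principal series and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study De Commer's $q$-deformations of real semisimple Lie groups, for $0<q<1$ and in arbitrary rank. We show that their group C$^*$-algebras are of type I, that every simple Harish-Chandra module embeds in a principal series, and that the simple ones of real rank at least two have Kazhdan's property (T). The main tool is a $q$-commutation relation for leading matrix coefficients, modelled on the one for leading quantum minors in the reflection equation algebra.
\end{abstract}

\maketitle

\section*{Introduction}

Let $0<q<1$, and let $\mfg_\R$ be a real form of a complex semisimple Lie algebra $\mfg$. The Satake diagram of $\mfg_\R$ gives rise to Letzter's left coideal $*$-subalgebra $\mcI$ of $U=U_q(\mfg)$, which deforms the enveloping algebra of a maximal compact subalgebra. The Hopf $*$-algebra $\mcO$ of matrix coefficients of $U$ contains the \emph{quantum symmetric space}
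\[
\mcB=\{b\in\mcO\mid b(xy)=\eps(x)b(y)\textrm{ for all }x\in\mcI,\ y\in U\},
\]
on which $U$ acts by $(y\rhd b)(y')=b(y'y)$. De Commer's quantization of $\mfg_\R$ \cite{DC24} is the $*$-algebra $\mcD$ generated by $\mcB$ and $\mcI$ with the relations
\begin{equation}\label{EqCross}
xb=(x_{(1)}\rhd b)x_{(2)},\qquad x\in\mcI,\ b\in\mcB.
\end{equation}
Here $\mcB$ takes the place of the enveloping algebra of the solvable Iwasawa factor.

\begin{Def*}
A \emph{$K$-type} is a simple $\mcI$-module which occurs in a finite dimensional $U$-module. A \emph{Harish-Chandra module} is a $\mcD$-module which is a direct sum of $K$-types, with arbitrary multiplicities. A \emph{unitary representation} is the Hilbert space completion of a Harish-Chandra module with an invariant inner product.
\end{Def*}

The unitary representations are the non-degenerate representations of a C$^*$-algebra $C_q^*(G_\R)$, the quantized group C$^*$-algebra of \cite{DC24}.

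Their theory has been worked out in two cases. For $SL(2,\R)$, De Commer and Dzokou Talla classified the irreducible representations and decomposed the regular one \cite{DCDT24a,DCDT24b}, and Gaudillot-Estrada has studied parabolic induction. For complex groups, realized as Drinfeld doubles, the simple modules are known from the work of Joseph and Letzter \cite{JL95,VY20}, and Arano proved property (T) in higher rank \cite{Ara17,Ara18}. For a general real form it has, as far as we know, remained open whether the basic theorems of Harish-Chandra, Casselman and Kazhdan survive quantization. We prove the following three results.

\begin{TheoIntro}\label{TheoA}
An irreducible unitary representation contains each $K$-type $\mu$ at most $\dim\mu$ times. The C$^*$-algebra $C_q^*(G_\R)$ is liminal, and in particular of type I.
\end{TheoIntro}

Restricting $\mcB$ to the maximal torus gives a family of characters $\eps_t$, indexed by a complex torus $A$. Inducing them gives the \emph{principal series} $\Pi(t)$.

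\begin{TheoIntro}\label{TheoB}
Every simple Harish-Chandra module is a submodule of $\Pi(t)$ for some $t\in A$.
\end{TheoIntro}

\begin{TheoIntro}\label{TheoC}
If $\mfg_\R$ is simple of real rank at least two, then the trivial representation is an isolated point of the spectrum of $C_q^*(G_\R)$.
\end{TheoIntro}

We do not decide property (T) in real rank one, and we do not determine the composition factors of the principal series.

Our starting point is the theory of shapes of De Commer and Moore \cite{DCMo24}. They show that the first non-vanishing quantum minors in an irreducible representation of the reflection equation algebra $q$-commute with the generators, and they extract from these minors a discrete invariant. Normal elements of this kind go back to Soibelman and Joseph \cite{Jos95}. In $\mcB$, the same part is played by the \emph{leading coefficients} $f_\lambda$ of the spherical representations. They are not normal, but they $q$-commute with homogeneous elements after restriction to a Borel subalgebra, and this restriction is injective. The resulting identity (Proposition \ref{PropKey}) shows that high powers of $f_\lambda$ contract an ideal of $\mcB$, much as a split torus contracts a unipotent radical. It replaces both the asymptotic expansions in Casselman's theorem \cite{CM82} and the group conjugation in the Mautner phenomenon \cite{Moo66}.

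Several other ingredients are adapted from the classical theory. Theorem \ref{TheoA} follows Godement's polynomial identity argument \cite{God52}, and Proposition \ref{PropSubq} follows Lepowsky's proof of the subquotient theorem \cite{Lep73}. The passage from almost invariant vectors to a cocycle is as in \cite{Sha00}.

Section \ref{SecSym} treats spherical functions and leading coefficients. In Section \ref{SecHC} we introduce the principal series and prove Theorem \ref{TheoA}. Sections \ref{SecSub} and \ref{SecT} contain the proofs of Theorems \ref{TheoB} and \ref{TheoC}.

We use the following notation. The simple roots are $\alpha_i$ for $i\in I$, the weight and root lattices are $P$ and $Q$, and $\rho$ is the half sum of the positive roots. We write $|\lambda|$ for the Euclidean norm of a weight. The algebra $U$ has generators $E_i,F_i$ and $K_\omega$ for $\omega\in P$. With $K_i=K_{\alpha_i}$, we have
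\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\quad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\quad E_i^*=F_iK_i,\quad K_\omega^*=K_\omega.
\]
The subalgebra $U^{\geq}$ is generated by the $E_i$ and $K_\omega$, and $U^{\leq}$ by the $F_i$ and $K_\omega$. A \emph{$U$-module} is finite dimensional and unitary, with weights in $P$. The irreducible ones are the $V_\lambda$, with unit highest weight vector $v_\lambda$. Inner products are linear in the second variable, and $c_{\xi,v}(y)=\langle\xi,yv\rangle$. A subscript $+$ on an algebra denotes the kernel of the counit.

\section{Quantum symmetric spaces}\label{SecSym}

\subsection{The coideal and its Levi parts}

Let $(I_\bullet,\tau)$ be the Satake diagram, and $\Theta$ the associated involution of $P$. Nodes outside $I_\bullet$ are called \emph{white}. Let $\mcM$ be generated by the $E_j,F_j$ with $j\in I_\bullet$ and the $K_\omega$ with $\Theta\omega=\omega$. The coideal $\mcI$ is generated by $\mcM$ and one element $B_i$ for each white node \cite[(2.4)]{Let03}. These satisfy
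\begin{equation}\label{EqGen}
B_i\in F_iK_i+U^{\geq},\qquad \Delta(B_i)\in K_i\otimes B_i+U\otimes\mcM,\qquad B_i^*\in\mcM B_{\tau(i)}\mcM.
\end{equation}
The last condition restricts the parameters of $\mcI$. It can always be met \cite[Section 3]{Let03}, \cite{DCM20}, and we allow any of Letzter's parameters for which it holds.

A \emph{Levi subset} is a $\tau$-stable set $J$ with $I_\bullet\subseteq J\subseteq I$. Let $U_J'$ be generated by $\mcM$ and the $E_j,F_j,K_j^{\pm1}$ with $j\in J$, and let $U_J$ be generated by $U_J'$ and all $K_\omega$. Then $\mcM$ and the $B_j$ with $j\in J$ generate a left coideal $*$-subalgebra $\mcI_J\subseteq U_J'$.

By \eqref{EqGen} and induction on the number of factors $F_j$, we have $U=\mcI U^{\geq}$. For a $U$-module $V$, the space $v_\lambda\otimes V$ is $U^{\geq}$-stable and generates $V_\lambda\otimes V$. Hence, for every $\mcI$-submodule $\mu\subseteq V$,
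\begin{equation}\label{EqCyclic}
\mcI(v_\lambda\otimes\mu)=V_\lambda\otimes\mu.
\end{equation}
In particular, a non-zero $\mcI$-invariant vector of $V_\lambda$ is not orthogonal to $v_\lambda$, and it is unique up to a scalar. The same holds for each pair $(U_J,\mcI_J)$.

Let $\Lambda\subseteq P$ be the lattice generated by the highest weights of the classical spherical representations, and $\Lambda^+$ its dominant part. It spans the $(-1)$-eigenspace of $\Theta$, and its rank is the real rank of $\mfg_\R$. The restricted Weyl group $W$ acts on $\Lambda$. It is generated by the reflections obtained by restricting the longest elements of the Levi subsets $I_\bullet\cup\{i,\tau(i)\}$. For each white node $i$, we fix a non-zero $\varpi_i\in\Lambda^+$ orthogonal to all $\alpha_j$ with $j\notin\{i,\tau(i)\}$.

\begin{Theorem}[{Letzter \cite[Section 3]{Let03}}]\label{TheoLet}
The module $V_\lambda$ has a non-zero $\mcI$-invariant vector if and only if $\lambda\in\Lambda^+$. All weights of this vector lie in $\Lambda$.\footnote{Letzter takes $q$ to be an indeterminate. Existence passes to real $q$, because the solution space of a linear system can only grow under specialization. Conversely, an invariant vector forces $\Theta\lambda=-\lambda$. The remaining parity condition, at the nodes with $\Theta\alpha_i=-\alpha_i$, follows from the spectrum of $B_i$ computed in \cite{Koo93}. The assertion on weights follows from uniqueness, since the elements of the torus which are trivial on $\Lambda$ normalize $\mcI$.}
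\end{Theorem}

We normalize the invariant vector $u_\lambda$ by $\langle u_\lambda,v_\lambda\rangle=1$, and write $u_{\lambda,\gamma}$ for its component of weight $\gamma$. Then
\[
\mcB=\bigoplus_{\lambda\in\Lambda^+}\mcB(\lambda),\qquad \mcB(\lambda)=\{c_{u_\lambda,v}\mid v\in V_\lambda\}\cong V_\lambda.
\]

\begin{Def}
The \emph{leading coefficients} are the highest weight vectors $f_\lambda=c_{u_\lambda,v_\lambda}\in\mcB$.
\end{Def}

We have $f_\lambda f_\nu=f_{\lambda+\nu}$ and $\eps(f_\lambda)=1$. As $u_{\lambda+\nu}$ is the orthogonal projection of $u_\lambda\otimes u_\nu$ onto $V_{\lambda+\nu}$, there is a constant $C$ with
\begin{equation}\label{EqNorm}
1\leq\|u_\lambda\|\leq C^{|\lambda|}.
\end{equation}

For a Levi subset $J$, let $\mcB_J$ be the image and $\mfn_J$ the kernel of the restriction of $\mcB$ to $U_J$. The $*$-algebra $\mcB_J$ is spanned by coefficients $c_{u,v}$ where $u$ is $\mcI_J$-invariant with weights in $\Lambda$. It contains the restrictions of the $f_\lambda$. When $\lambda\perp J$, this restriction is a unitary central element $e^\lambda$. So $\mcB_J$ is multiplicity free, and its highest weights are exactly the $J$-dominant elements of $\Lambda$.

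In particular $\mcB_{I_\bullet}=\C[\Lambda]$. We put $\mfn=\mfn_{I_\bullet}$ and $A=\Hom(\Lambda,\C^\times)$. For $t\in A$ we have the character $\eps_t$ of $\mcB$ given by $e^\gamma\mapsto t^\gamma$. Thus
\[
\eps_t(c_{u,v})=\langle\bar tu,v\rangle,\qquad \bar tu=\sum_\gamma\overline{t^\gamma}u_\gamma.
\]

The proof of Theorem \ref{TheoB} is by induction over Levi subsets. \emph{Until the end of Section \ref{SecSub}, we therefore allow $(U,\mcI,\mcB)$ to be any of the triples $(U_J,\mcI_J,\mcB_J)$, and we drop $J$ from the notation.} The symbols $I,Q,W,\Lambda^+$ and $\mfn$ then refer to this triple.

\subsection{Spherical functions}

Let $\mcZ\subseteq\mcB$ be the subalgebra of $\mcI$-invariants for $\rhd$. It has the basis $z_\lambda=c_{u_\lambda,u_\lambda}$. Let $b\mapsto b^\natural$ be the $\mcI$-linear projection of $\mcB$ onto $\mcZ$. It satisfies $(bz)^\natural=b^\natural z$ for $z\in\mcZ$, and
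\[
f_\lambda^\natural=\frac{z_\lambda}{\|u_\lambda\|^2},\qquad z_\lambda(t):=\eps_t(z_\lambda)=\sum_\gamma\|u_{\lambda,\gamma}\|^2t^\gamma.
\]
The next lemma is a form of the main theorem of \cite{Let03}. We include a proof for real $q$. Write $q^\rho\in A$ for $\gamma\mapsto q^{(\rho,\gamma)}$.

\begin{Lem}\label{LemWeyl}
The function $\gamma\mapsto q^{(\rho,\gamma)}\|u_{\lambda,\gamma}\|^2$ is $W$-invariant. Restriction identifies $\mcZ$ with the invariants in $\C[\Lambda]$ for the action $w\cdot t=q^\rho w(q^{-\rho}t)$.
\end{Lem}

\begin{proof}
The second claim follows from the first, since the $z_\lambda$ are then triangular with respect to the orbit sums.

Let $J=I_\bullet\cup\{i,\tau(i)\}$, with reflection $s\in W$. Splitting $V_\lambda$ orthogonally under $U_J$, it suffices to consider a non-zero $\mcI_J$-invariant vector $u$, with weights in $\Lambda$, in an irreducible $U_J$-module $V$. The element $\chi=\gamma+s\gamma\in\Lambda$ is the same for all weights $\gamma$ of $u$, and $\chi\perp J$.

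Let $V^\vee$ be the dual module formed with the inverse antipode. It is unitary for the norm $\|\langle v,-\rangle\|^2=\langle v,K_{2\rho}v\rangle$. Applying $\langle u,-\rangle$ to $x_{(2)}S^{-1}(x_{(1)})=\eps(x)$ shows that this functional is $\mcI_J$-invariant in $V^\vee$. Comparing highest weights, there is a unitary $U_J'$-isomorphism $V^\vee\cong V$ which shifts weights by $\chi$. It sends $\langle u,-\rangle$ to a multiple of $u$. So $\|u_{s\gamma}\|^2=Cq^{(2\rho,\gamma)}\|u_\gamma\|^2$ for some $C>0$. Using this twice gives $C=q^{-(\rho,\chi)}$, as required.
\end{proof}

Hence $\mcZ$ is commutative and noetherian, $\C[\Lambda]$ is a finite $\mcZ$-module, and every character of $\mcZ$ comes from a point of $A$. Since $\rho$ is regular on $\Lambda$, the map $A\to\operatorname{Spec}\mcZ$ is \'etale at $1$. The only unitary point in the fibre through $1$ is $1$ itself.

\begin{Lem}\label{LemNoDecay}
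Assume that there is a white node, and let $t\in A$. Then there is an $r>0$ such that $r^{-|\lambda|}z_\lambda(t)$ is unbounded on $\Lambda^+\cap Q$.
\end{Lem}

\begin{proof}
The $z_\lambda$ with $\lambda\in\Lambda^+\cap Q$ span a subalgebra $\mcZ'\neq\C$. Give it the inner product $h(z^*z')$, with $h$ the Haar state. By the Schur orthogonality relations and \eqref{EqNorm}, the $z_\lambda$ are orthogonal, with norms at least $C^{-|\lambda|}$ for some $C$. Let $p_\lambda$ be their normalizations. Multiplication by $z\in\mcZ'$ has a bounded matrix $(a_{\nu\lambda})$ in this basis, and $a_{\nu\lambda}=0$ when $|\nu-\lambda|$ is large. As $\natural$ is an orthogonal projection, the adjoint operator is multiplication by $z^\dagger=(z^*)^\natural\in\mcZ'$.

Suppose that the lemma fails for $t$. Since $p_\lambda(s)$ grows at most exponentially in $\lambda$, locally uniformly in $s$, the series
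\[
k(s)=\sum_\lambda\overline{p_\lambda(t)}\,p_\lambda(s)
\]
defines a holomorphic function on $A$. By absolute convergence,
\[
z(s)k(s)=\sum_{\nu,\lambda}\overline{p_\lambda(t)}\,a_{\nu\lambda}\,p_\nu(s)=\sum_\nu\overline{(z^\dagger p_\nu)(t)}\,p_\nu(s)=\overline{z^\dagger(t)}\,k(s).
\]
Taking $z$ non-constant, we find $k=0$. But $k(t)\geq|p_0(t)|^2=1$.
\end{proof}

\subsection{Leading coefficients}

The following identity underlies Theorems \ref{TheoB} and \ref{TheoC}.

\begin{Prop}\label{PropKey}
Let $\kappa\in\Lambda^+$, and put $f=f_\kappa$ and $J=\{j\in I\mid(\kappa,\alpha_j)=0\}$. Assume $J\neq I$, and let $\delta$ be the least positive value of $(\kappa,\alpha_j)$. For each $b\in\mcB$ there are an integer $m\geq0$ and finitely many elements $b_d\in\mcB$, indexed by real numbers $d\geq0$, such that
\begin{equation}\label{EqKey}
f^nb=\sum_dq^{nd}\,b_d\,f^{n-m},\qquad n\geq m.
\end{equation}
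We have $b_d\in\mfn$ for $d>0$, and $\eps(b_0)=\eps(b)$. If $b\in\mfn_J^k$, then $b_d=0$ for $d<k\delta$.
\end{Prop}

\begin{proof}
Restrict $\mcB$ to $U^{\geq}$. Each $f_\lambda$ becomes the character $e^\lambda$ by which $U^{\geq}$ acts on $v_\lambda$. The kernel of the restriction is stable under the $E_i\rhd$. If it were non-zero, it would contain a non-zero combination of the $f_\lambda$. As distinct characters are linearly independent, the restriction is injective.

Give an element of $U^{\geq}$ of weight $\beta$ the degree $(\kappa,\beta)$. This grades the algebra of matrix coefficients on $U^{\geq}$. For $g$ of degree $d$, the formula for $\Delta(E_i)$ gives
\[
e^\kappa g=q^dg\,e^\kappa.
\]
Write the restriction of $b$ as $\sum_dg_d$, summed over a set of $m+1$ degrees. The operator $T_a(b')=fb'-q^ab'f$ preserves $\mcB$, and acts in degree $d$ as right multiplication by $(q^d-q^a)e^\kappa$. Applying the $T_a$ for all degrees $a\neq d$ in our set, we see that $g_de^{m\kappa}$ is the restriction of an element $b_d\in\mcB$. Now \eqref{EqKey} holds after restriction, and hence in $\mcB$.

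Elements of positive degree vanish on the torus, which gives the statements on $b_d$ and $b_0$. Finally, the degree zero part of $U^{\geq}$ lies in $U_J$. So elements of $\mfn_J$ have all their degrees at least $\delta$.
\end{proof}

\begin{Exa}
For $\mfg_\R=\mathfrak{su}(p,N-p)$, the algebra $\mcB$ is a quotient of the reflection equation algebra \cite{DCM20}. Up to scalars and adjoints, the $f_\lambda$ are monomials in its off-diagonal corner minors. These are among the leading minors which \cite{DCMo24} attaches to the shape of the character $\eps$. We will not need this description.
\end{Exa}

\section{Harish-Chandra modules and principal series}\label{SecHC}

\subsection{Basic constructions}

For $t\in A$, let $\Pi(t)$ be the span of the matrix coefficients of the $K$-types, viewed as functionals on $\mcI$. It is a Harish-Chandra module for
\[
(xc)(y)=c(yx),\qquad (bc)(y)=\eps_t(y_{(1)}\rhd b)\,c(y_{(2)}),\qquad x,y\in\mcI,\ b\in\mcB.
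\]
It contains each $K$-type $\mu$ exactly $\dim\mu$ times, and on coefficients of $U$-modules we have
\begin{equation}\label{EqPS}
c_{u,v}\cdot(c_{\xi,w}|_\mcI)=c_{\bar tu\otimes\xi,\,v\otimes w}|_\mcI.
\end{equation}
Let $\C_t$ be the $\mcB$-module given by $\eps_t$. For any Harish-Chandra module $X$, evaluation at $1\in\mcI$ gives
\begin{equation}\label{EqFrob}
\Hom_\mcD(X,\Pi(t))\cong\Hom_\mcB(X,\C_t).
\end{equation}
The inverse sends $\ell$ to the map which takes $m\in X$ to the functional $y\mapsto\ell(ym)$.

Next, let $V$ be a $U$-module, and let $\mathscr R=\sum r_1\otimes r_2$ be the universal $R$-matrix, with first leg in $U^{\geq}$ and second leg in $U^{\leq}$. Then $V\otimes X$ is a Harish-Chandra module, with $\mcI$ acting through $\Delta$ and
\begin{equation}\label{EqTens}
b(v\otimes m)=\sum r_2v\otimes(r_1\rhd b)m.
\end{equation}
In particular $f_\lambda(v\otimes m)=K_{-\lambda}v\otimes f_\lambda m$. A complete $U^{\leq}$-stable flag of $V$ filters $V\otimes X$ by $\mcB$-submodules. The subquotients are copies of $X$, twisted by automorphisms $K_\omega\rhd$ of $\mcB$. These automorphisms preserve each $\mfn_J$, so
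\begin{equation}\label{EqTensN}
X=\mfn_JX\quad\Longrightarrow\quad V\otimes X=\mfn_J(V\otimes X).
\end{equation}

Finally, for a finite direct sum $\mu$ of $K$-types, put
\[
\Ind(\mu)=\mcD\otimes_\mcI\mu=\mcB\otimes\mu,\qquad \mcE_\mu=\End_\mcD(\Ind(\mu))=\Hom_\mcI(\mu,\mcB\otimes\mu).
\]
The module $\Ind(\mu)$ is projective among Harish-Chandra modules.

\subsection{Admissibility}

\begin{Lem}\label{LemSymbol}
The action of $\mcE_\mu$ on $\Ind(\mu)/\mfn\Ind(\mu)=\C[\Lambda]\otimes\mu$ is faithful. So $\mcE_\mu$ embeds in the algebra of matrices of size $\dim\mu$ over $\C[\Lambda]$.
\end{Lem}

\begin{proof}
Write $0\neq\phi\in\mcE_\mu$ as a sum of $\mcI$-linear maps $\phi_\lambda:\mu\to V_\lambda\otimes\mu$, and take $\lambda$ maximal with $\phi_\lambda\neq0$. Modulo $\mfn$, the coefficient of $e^\lambda$ in $\phi$ is $(\langle v_\lambda,-\rangle\otimes1)\phi_\lambda$. If it vanishes, the range of $\phi_\lambda$ is an $\mcI$-submodule orthogonal to $v_\lambda\otimes\mu$. It is then zero by \eqref{EqCyclic}, a contradiction.
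\end{proof}

Harish-Chandra modules are the same as non-degenerate modules over the $*$-algebra
\[
\mcC=\mcB\otimes\bigoplus_\mu\End(\mu),
\]
where $\mu$ runs over the $K$-types and the product is determined by \eqref{EqCross}. The algebra $C_q^*(G_\R)$ is the C$^*$-envelope of $\mcC$. Note that $\mcB$ is bounded in every unitary representation, because $\sum_kc_{u,e_k}c_{u,e_k}^*=\|u\|^2$ for an orthonormal basis $(e_k)$.

\begin{proof}[Proof of Theorem \ref{TheoA}]
Let $\Hsp$ be an irreducible unitary representation, and let $e\in\End(\mu)$ be a minimal projection. Then $\mcC e\cong\Ind(\mu)$, so $e\mcC e$ is the opposite algebra of $\mcE_\mu$. By Lemma \ref{LemSymbol} and the Amitsur--Levitzki theorem, it satisfies the standard identity of degree $2\dim\mu$. Its image is strongly dense in $B(e\Hsp)$, and the identity is multilinear. So $B(e\Hsp)$ satisfies it too, which forces $\dim e\Hsp\leq\dim\mu$. It follows that $\mcC$ acts by finite rank operators, and $C_q^*(G_\R)$ by compact ones.
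\end{proof}

In particular, the $K$-finite vectors of an irreducible unitary representation form a simple Harish-Chandra module.

\subsection{The subquotient theorem}

\begin{Prop}\label{PropSubq}
Every simple Harish-Chandra module $X$ is a subquotient of some $\Pi(t)$.
\end{Prop}

\begin{proof}
Choose a $U$-module $V$ with $X^V:=\Hom_\mcD(\Ind(V),X)\neq0$. As $\Ind(V)$ is projective, $X^V$ is a simple right $\mcE_V$-module, and it suffices to find it among the composition factors of some $\Pi(t)^V$. By Lemma \ref{LemSymbol}, $\mcE_V$ is an algebra of countable dimension which satisfies a polynomial identity. So $X^V$ is finite dimensional, by Kaplansky's theorem.

Put $N=\Ind(V)/\mfn\Ind(V)$ and $\mathcal S=\End_{\C[\Lambda]}(N)$, so that $\mcE_V\subseteq\mathcal S$. The braiding identifies $\Ind(V)$ with the module $V\otimes\mcB$ of \eqref{EqTens}. Right multiplication on $\mcB$ therefore gives a homomorphism $\mcZ\to\mcE_V$, and this action preserves the filtration coming from a flag of $V$. Modulo $\mfn$, each subquotient of the filtration is $\C[\Lambda]$ with its usual $\mcZ$-action. By Lemma \ref{LemWeyl}, $N$ is a finite $\mcZ$-module. Hence so is $\mathcal S\cong N^{\dim V}$, for multiplication on the left.

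Let $\mathfrak a\subseteq\mcZ$ be the annihilator of $X^V$, an ideal of finite codimension. By the Artin--Rees lemma, $\mcE_V\cap\mathfrak a^k\mathcal S\subseteq\mathfrak a\mcE_V$ for some $k$. Now $\mathfrak a^k\mathcal S$ is a $\C[\Lambda]$-submodule of $\mathcal S$ of finite codimension. So it contains $\mathfrak b\mathcal S$ for an ideal $\mathfrak b\subseteq\C[\Lambda]$ of finite codimension. Thus $\mcE_V$ acts on $X^V$ through its image in $\mathcal S/\mathfrak b\mathcal S$, and $X^V$ is an $\mcE_V$-composition factor of a simple right $\mathcal S/\mathfrak b\mathcal S$-module. By \eqref{EqFrob}, such a module has the form $\Hom_{\C[\Lambda]}(N,\C_t)=\Pi(t)^V$.
\end{proof}

Call a functional on a Harish-Chandra module \emph{$K$-finite} if it vanishes on all but finitely many isotypic components.

\begin{Cor}\label{CorGrowth}
Let $X$ be simple, and $Y=V\otimes X$ for a $U$-module $V$. Then $Y$ has finite multiplicities. There is an $R\geq1$ such that, for all $K$-finite functionals $\xi$ and all $b\in\mcB$ and $y\in Y$,
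\[
\xi(f_\nu bf_\lambda y)=O(R^{|\nu|+|\lambda|}),\qquad \nu,\lambda\in\Lambda^+.
\]
\end{Cor}

\begin{proof}
A $K$-finite functional on $\Pi(t)$ is evaluation at an element of $\bigoplus_\mu\End(\mu)$. Such an element acts on all $U$-modules with a uniform bound. By \eqref{EqPS}, the left hand side for $\Pi(t)$ is therefore $O(\|\bar tu_\nu\|\,\|\bar tu_\lambda\|)$. By \eqref{EqNorm}, this gives the estimate for $\Pi(t)$, with $R$ depending only on $t$. The estimate passes to the subquotient $X$, since $K$-finite functionals extend. It passes to $V\otimes X$ by \eqref{EqTens}, after enlarging $R$. Finite multiplicities pass to $X$ and $Y$ as well.
\end{proof}

\section{The subrepresentation theorem}\label{SecSub}

By \eqref{EqFrob}, Theorem \ref{TheoB} is a consequence of the following statement.

\begin{Theorem}\label{TheoJac}
If $X$ is a non-zero finitely generated Harish-Chandra module, then $\Hom_\mcB(X,\C_t)\neq0$ for some $t\in A$.
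\end{Theorem}

\begin{proof}
Note that $X$ is finitely generated over $\mcB$. We use induction on the number of white nodes. If there are none, then $\mcB=\C[\Lambda]$, and the Nullstellensatz applies.

Otherwise we may pass to a quotient and assume that $X$ is simple. For a white node $i$, put $J(i)=I\setminus\{i,\tau(i)\}$. Then $X/\mfn_{J(i)}X$ is a finitely generated Harish-Chandra module for the Levi triple attached to $J(i)$. If it is non-zero for some $i$, the induction hypothesis finishes the proof. So assume that $X=\mfn_{J(i)}X$ for all $i$. We will contradict Lemma \ref{LemNoDecay}.

Choose a $U$-module $V$ such that $Y=V\otimes X$ has non-zero $\mcI$-invariants. These form a finite dimensional $\mcZ$-module, so they carry a non-zero functional $\xi$ on which $\mcZ$ acts by evaluation at some $t\in A$. Extend $\xi$ by zero to the other $K$-types, and take an invariant vector $y$ with $\xi(y)=1$. As $b\mapsto by$ is $\mcI$-linear,
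\begin{equation}\label{EqSphCoef}
\xi(f_\lambda y)=\xi(f_\lambda^\natural y)=\frac{z_\lambda(t)}{\|u_\lambda\|^2}.
\end{equation}

Fix $k\geq1$ and a white node $i$, and put $f=f_{\varpi_i}$. By \eqref{EqTensN}, $y$ is a finite sum of vectors $by'$ with $b\in\mfn_{J(i)}^k$. For $\lambda=\nu+n\varpi_i$ with $\nu\in\Lambda^+$ and $n$ large, Proposition \ref{PropKey} gives
\[
\xi(f_\lambda by')=\sum_{d\geq k\delta}q^{nd}\,\xi(f_\nu b_df^{n-m}y').
\]
By Corollary \ref{CorGrowth}, it follows that
\[
\xi(f_\lambda y)=O\bigl(q^{k\delta n}R^{|\nu|+n|\varpi_i|}\bigr),
\]
where $R$ and $\delta$ do not depend on $k$.

There are constants $c,C>0$ such that every $\lambda\in\Lambda^+\cap Q$ can be written as $\nu+n\varpi_i$, for some $i$, with $n\geq c|\lambda|-1$ and $|\nu|+n|\varpi_i|\leq C|\lambda|$. Since $k$ is arbitrary, $\xi(f_\lambda y)=O(r^{|\lambda|})$ on $\Lambda^+\cap Q$ for every $r>0$. By \eqref{EqSphCoef} and \eqref{EqNorm}, the same is true of $z_\lambda(t)$. This contradicts Lemma \ref{LemNoDecay}.
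\end{proof}

\begin{Rem}
The characters $\eps_t$ are $\mcM$-invariant, so left translation by $\mcM$ commutes with $\mcD$ on $\Pi(t)$. This splits $\Pi(t)$ into modules $\Pi(\sigma,t)$, where $\sigma$ is a simple $\mcM$-module and $\mu$ occurs with multiplicity $[\mu:\sigma]$. Each simple Harish-Chandra module embeds in one of these summands.
\end{Rem}

\section{Property (T)}\label{SecT}

We return to the full triple $(U,\mcI,\mcB)$, and assume that $\mfg_\R$ is simple. Then $W$ acts irreducibly on $\Lambda_\C=\Lambda\otimes\C$. For $v\in\Lambda_\C$, let $\partial_v:\mcB\to\C$ be restriction to $\C[\Lambda]$ followed by $e^\gamma\mapsto(v,\gamma)$.

\subsection{Isolation of the trivial representation}

\begin{proof}[Proof of Theorem \ref{TheoC}]
Let $e$ be the projection onto the trivial $K$-type, so that $e\mcC e\cong\mcZ$. The irreducible representations with $e\neq0$ form an open subset of the spectrum, homeomorphic to the spectrum of the commutative algebra $eC_q^*(G_\R)e$. Suppose that the trivial representation is not isolated. By Lemma \ref{LemWeyl}, there are then unitary representations with $\mcI$-invariant unit vectors whose states on $\mcB$ are
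\[
\phi_n(b)=\eps_{t_n}(b^\natural),\qquad t_n\to1,\quad t_n\neq1.
\]
After passing to a subsequence, there are $a_n>0$ and $0\neq v\in\Lambda_\C$ such that $a_n(\phi_n-\eps)$ converges pointwise to
\[
\psi(b)=\partial_v(b^\natural).
\]
The forms $\phi_n(b^*b')$ on $\mcB=\Ind(\C)$ are positive and $\mcD$-invariant. Hence so is the form $\psi(b^*b')$ on the submodule $\mcB_+$. Let $\Hsp$ be the resulting unitary representation, and let $\eta(b)\in\Hsp$ be the class of $b-\eps(b)$. Then
\begin{equation}\label{EqCoc}
\eta(bb')=b\eta(b')+\eps(b')\eta(b),
\end{equation}
and $\psi(bb')=\langle\eta(b^*),\eta(b')\rangle$ for $b,b'\in\mcB_+$.

Fix a white node $i$, and put $f=f_{\varpi_i}$ and $J=I\setminus\{i,\tau(i)\}$. Put also
\[
\mathcal N=\mfn_J+\mcB_+^2+(\mcI_J)_+\rhd\mcB.
\]
We need three facts.
\begin{enumerate}
\item\label{P1} The powers of $f$ are bounded on $\Hsp$, and their Ces\`aro means tend strongly to zero.
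\item\label{P2} If $b\in\mcB_+$ and $\partial_{\varpi_i}b=0$, then $b\in\mathcal N$.
\item\label{P3} If $b\in\mathcal N$, then the Ces\`aro means of $\psi(f^nb)$ tend to zero.
\end{enumerate}
They are proved below, in Lemmas \ref{LemP1}, \ref{LemP2} and \ref{LemP3}.

For $z\in\mcZ_+$ we have $\psi(f^nz)=\partial_v((f^n)^\natural z)=\partial_vz$ for all $n$. By \eqref{P2} and \eqref{P3}, $\partial_{\varpi_i}z=0$ therefore implies $\partial_vz=0$. Since $A\to\operatorname{Spec}\mcZ$ is \'etale at $1$, this means $v\in\C\varpi_i$. That holds for every white node $i$. As $\Lambda$ has rank at least two, we obtain $v=0$, a contradiction.
\end{proof}

\subsection{Fixed vectors of a leading coefficient}

We keep the notation $f$ and $J$. The following is a version of the Mautner phenomenon.

\begin{Prop}\label{PropMautner}
In any unitary representation $\Hsp$, the powers of $f$ are bounded. Their Ces\`aro means converge strongly to the orthogonal projection $p$ onto $\Ker(f-1)$. This projection is an intertwiner, and $\mfn p=0$.
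\end{Prop}

\begin{proof}
Since $f$ is unitary in $\mcB_J$, we have $r=ff^*-1\in\mfn_J$. By \eqref{EqKey},
\[
f^{n+1}(f^{n+1})^*=f^n(f^n)^*+\sum_{d\geq\delta}q^{nd}r_df^{n-m}(f^n)^*.
\]
So $M_n=\max_{k\leq n}\|f^k\|$ satisfies $M_{n+1}^2\leq(1+Cq^{n\delta})M_n^2$ for $n\geq m$, and is bounded.

Using \eqref{EqKey} again, $f^n\to0$ strongly on the closed span of $\mfn_J\Hsp$. On the orthogonal complement of this space, $\mcB$ acts through $\mcB_J$, where $f$ is central and unitary. The mean ergodic theorem now gives the convergence to $p$, and shows that $p$ commutes with $\mcB$.

We next show that $p$ commutes with $\mcI$. Let $X=\bigoplus_\mu\Hsp_\mu$ be the space of $K$-finite vectors, and view $\Hsp$ inside the $\mcI$-module $\prod_\mu\Hsp_\mu$. We claim that $pX$ is an $\mcI$-submodule. As $f$ is invariant under $U_J'\rhd$, it commutes with $\mcI_J$ in $\mcD$. So $ypx=pyx$ for $y\in\mcI_J$ and $x\in X$. For $B=B_i$ or $B=B_{\tau(i)}$, equations \eqref{EqCross} and \eqref{EqGen} give $Bf=q^afB+g$, with $a>0$ and $g\in\mcB\mcM$. Hence
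\[
Bf^nx=q^{na}f^nBx+\sum_{k<n}q^{ka}f^kgf^{n-1-k}x.
\]
Take Ces\`aro means and pair with $K$-finite vectors. Since $\mcM$ commutes with $f$, we get $Bpx=(1-q^a)^{-1}pgx$. This proves the claim.

For $y\in\mcI$ and $x,x'\in X$, the vectors $ypx$ and $y^*px'$ thus lie in $p\Hsp$. Computing one $K$-type at a time,
\[
\langle y^*x',px\rangle=\langle px',ypx\rangle=\langle y^*px',px\rangle=\langle x',pyx\rangle.
\]
So the form $\langle x',px\rangle$ on $X$ is $\mcI$-invariant, and $p$ is an intertwiner.

It remains to show that $\mfn$ vanishes in every unitary representation in which $f=1$. We may assume that the representation is irreducible. Let $Y$ be its module of $K$-finite vectors. By \eqref{EqCyclic}, each isotypic component $Y_\mu$ is stable under $\mcB(\varpi_i)$. It is then stable under the $*$-algebra $\mcB'$ generated by $\mcB(\varpi_i)$, and it is finite dimensional by Theorem \ref{TheoA}.

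By Theorem \ref{TheoB} we may take $Y\subseteq\Pi(t)$. The evaluations at elements of $\mcI$ separate the points of $Y$. Each of them lies in a finite dimensional right $\mcB$-module $L$ of functionals on $Y$. The composition factors of $L$ are characters $\eps_s$, because $U$ is a pointed coalgebra whose group-like elements are the $K_\omega$. Now $L$ embeds $\mcB'$-linearly in the dual of a finite sum of spaces $Y_\mu$. So each such $\eps_s$ is a $*$-character on $\mcB'$. By Lemma \ref{LemWeyl}, the image of $\mcB(\varpi_i)$ in $\C[\Lambda]$ contains $e^{w\varpi_i}$ for all $w\in W$. Hence $|s^{w\varpi_i}|=1$ for all $w$, and $s$ is unitary by the irreducibility of $W$.

Take $\kappa\in\Lambda^+$ orthogonal to no white root. The eigenvalues of $f_\kappa$ on $L$ are unimodular, so its positive and negative powers grow at most polynomially. For $b\in\mfn$, equation \eqref{EqKey} gives
\[
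b=\sum_{d>0}q^{nd}f_\kappa^{-n}b_df_\kappa^{n-m}\qquad\textrm{on }L,
\]
and the right hand side tends to zero. So $b$ acts as zero on each $L$, and therefore on $Y$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{TheoC}}

The first lemma also holds for Levi triples, with the same proof.

\begin{Lem}\label{LemCoc}
Consider a $*$-representation of $\mcB$ in which $\mfn$ acts as zero. If $\eta$ is a linear map into this representation which satisfies \eqref{EqCoc}, then $\eta(\mfn)=0$.
\end{Lem}

\begin{proof}
Take $\kappa\in\Lambda^+$ orthogonal to no white root, and $b\in\mfn$. Applying $\eta$ to \eqref{EqKey} gives $f_\kappa^n\eta(b)=\sum_{d>0}q^{nd}\eta(b_d)$, which tends to zero. As $f_\kappa$ acts unitarily, $\eta(b)=0$.
\end{proof}

\begin{Lem}\label{LemP1}
Property \eqref{P1} holds.
\end{Lem}

\begin{proof}
By Proposition \ref{PropMautner}, we must show that $\eta_0=p\eta$ vanishes. This map satisfies \eqref{EqCoc}, and it factors through $\C[\Lambda]$ by Lemma \ref{LemCoc}.

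For $z\in\mcZ_+$ we have $\|\eta(z)\|^2=\partial_v((z^*)^\natural z)=0$. Since $\C[\Lambda]$ is commutative, it follows that
\[
z\eta_0(b)=(b-\eps(b))\eta_0(z)=0,\qquad b\in\mcB.
\]
So the spectral measure of $\eta_0(b)$, for the unitary action of $\Lambda$ on $p\Hsp$, is supported on the unitary points in the fibre of $A\to\operatorname{Spec}\mcZ$ through $1$. The only such point is $1$. Hence $\eta_0$ is a vector valued derivation of $\C[\Lambda]$ at $1$. It vanishes on $\mcZ$, so it is zero by the \'etale property.
\end{proof}

\begin{Lem}\label{LemP2}
Property \eqref{P2} holds.
\end{Lem}

\begin{proof}
By duality, it suffices to show that every $\mcI_J$-invariant derivation $\mcB_J\to\C$ at $\eps$ is a multiple of $\partial_{\varpi_i}$. By Lemma \ref{LemCoc} applied to $\mcB_J$, such a derivation equals $\partial_w$ for some $w\in\Lambda_\C$. On the summand of $\mcB_J$ of highest weight $\nu$, an invariant functional is a multiple of $\eps$. So $(w,\gamma)$ is the same for all weights $\gamma$ of the corresponding invariant vector. By Lemma \ref{LemWeyl}, these weights include the orbit of $\nu$ under the restricted Weyl group of $J$. Taking $\nu$ regular for this group, we get $w\perp\alpha_j$ for all $j\in J$. Hence $w\in\C\varpi_i$.
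\end{proof}

\begin{Lem}\label{LemP3}
Property \eqref{P3} holds.
\end{Lem}

\begin{proof}
We treat the three summands of $\mathcal N$ in turn. Let $b\in\mfn_J$. By \eqref{EqKey},
\[
\psi(f^nb)=\sum_{d\geq\delta}q^{nd}\bigl(\psi(b_d)+\langle\eta(b_d^*),\eta(f^{n-m})\rangle\bigr).
\]
This tends to zero, because $\|\eta(f^n)\|=O(n)$ by \eqref{EqCoc} and \eqref{P1}.

Let $b,b'\in\mcB_+$. Then all $b_d$ lie in $\mcB_+$, and
\[
\psi(f^nbb')=\sum_{d\geq0}q^{nd}\langle\eta(b_d^*),f^{n-m}\eta(b')\rangle.
\]
The Ces\`aro means of this sequence tend to zero by \eqref{P1}.

Finally, let $x\in(\mcI_J)_+$ and $b\in\mcB$. Since $f$ is $U_J'$-invariant and $\psi$ is $\mcI$-invariant, we have $\psi(f^n(x\rhd b))=\psi(x\rhd(f^nb))=0$.
\end{proof}

\end{document}
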